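\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}
\title[Orthogonal Complete Mappings]{Logarithmically Many Orthogonal Complete Mappings of Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hall-Paige conjecture, proved by Wilcox, Evans and Bray, says that a finite group with trivial or
noncyclic Sylow 2-subgroups has a complete mapping. We prove that every such group of order $n$ has at least
$c\log n$ pairwise orthogonal complete mappings, where $c>0$ is an absolute constant. Thus its Cayley table
belongs to a set of more than $c\log n$ mutually orthogonal latin squares, all obtained from it by permuting
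columns. For large $n$ we may take $c=10^{-5}$, and the proof does not then use the classification of finite
simple groups.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $G$ is a finite group of order $n>1$, and $\log$ is the natural logarithm. Following Wilcox
\cite{Wilcox}, we call $G$ \emph{good} when its Sylow 2-subgroups are trivial or noncyclic. A permutation
$\phi$ of $G$ is a \emph{complete mapping} if $x\mapsto x\phi(x)$ is bijective. Two complete mappings $\phi$
and $\psi$ are \emph{orthogonal} if $x\mapsto\phi(x)^{-1}\psi(x)$ is bijective. We write $\omega(G)$ for the
largest number of pairwise orthogonal complete mappings of $G$.

There is a more symmetric description. A \emph{difference matrix} with $k$ rows is a $k\times n$ matrix
$(g_{it})$ over $G$ such that $t\mapsto g_{it}^{-1}g_{jt}$ is bijective whenever $i\neq j$. Multiplying each
column on the left by a constant, we can put the columns in the form
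\[
  (1,\;x^{-1},\;\phi_1(x),\;\ldots,\;\phi_{k-2}(x)),\qquad x\in G.
\]
Hence such a matrix exists exactly when $\omega(G)\geq k-2$. With this normalisation, the arrays
$(a,t)\mapsto ag_{it}$ for $2\leq i\leq k$ are mutually orthogonal latin squares, and each is the Cayley table
of $G$ with its columns permuted.

Hall and Paige \cite{HP} showed that only good groups have complete mappings, and conjectured that they all do.
Wilcox \cite{Wilcox} proved that a smallest counterexample would be a sporadic simple group or the Tits group.
Evans \cite{Evans09} and Bray \cite{Bray} eliminated these groups, giving the following result.
\begin{prop}[\cite{HP,Wilcox,Evans09,Bray}]\label{HP}
We have $\omega(G)\geq1$ if and only if $G$ is good.
\end{prop}
For large groups this has been strengthened in two ways. Eberhard, Manners and Mrazovi\'c \cite{EMM} found the
asymptotic number of complete mappings, and M\"uyesser and Pokrovskiy \cite{MP} constructed complete mappings
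between random-like subsets of $G$. Both results concern matrices with three rows.

The problem of bounding $\omega(G)$ is surveyed by Evans \cite{Evans13,EvansBook}. Power maps, finite fields
and quotient groups give the following standard bounds.
\begin{prop}[see \cite{EvansBook}]
If $p$ is the least prime dividing $n$, then $p-2\leq\omega(G)\leq n-2$, and the upper bound is attained by
elementary abelian groups. If $N$ is a nontrivial proper normal subgroup, then
$\omega(G)\geq\min(\omega(N),\omega(G/N))$.
\end{prop}
Work of Ge \cite{Ge} and of Pan and Chang \cite{PanChang} gives $\omega(G)\geq2$ for good noncyclic abelian
groups. Loukaki \cite{Loukaki} has recently proved a simultaneous version of Proposition \ref{HP} for up to
$p-2$ automorphisms. All of these improvements depend on the structure of $G$ or on the factorisation of $n$.
We will show that
\begin{equation}\label{main}
  \omega(G)\geq10^{-5}\log n
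\end{equation}
for every sufficiently large good group (see Theorem \ref{final}). In fact the matrix can be required to omit
any small set of differences which satisfies the obvious necessary conditions (see Theorem \ref{tiling}).

The order of magnitude in (\ref{main}) is the one predicted by a random model. There are $n!^r$ choices of $r$
permutations, and they must make $\binom{r+1}2$ further maps bijective. If these were independent random maps,
the expected number of solutions would fall below $1$ at $r\approx2\log n$. This is only a heuristic. We do not
prove an upper bound for any family of groups, and we leave open whether $\omega(G)/\log n$ tends to infinity
over good groups.

In Section \ref{sec:abs} we view a difference matrix as a tiling, and show that it suffices to find approximate
tilings (see Theorem \ref{reduction}). We follow the absorption framework of Delcourt and Postle \cite{DP} and
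Keevash \cite{Keevash}, but use a reserve set that still works for logarithmically many rows.

In Section \ref{sec:round} we give a condition under which a fractional tiling can be rounded (see Proposition
\ref{round}). The proof is a random greedy process, descended from the method of R\"odl \cite{Rodl}.

When $k$ has order $\log n$, choosing columns uniformly at random is expected to stall with a constant
proportion of the differences unused. In Section \ref{sec:approx} we avoid this by dividing the differences
into classes and exhausting one class at a time, with help from later classes. This is in the spirit of
iterative absorption \cite{GKLO}. The classes come from a trace identity in $\F_{q^2}$ (see Lemma \ref{trace}).

\section{Reduction to Approximate Tilings}\label{sec:abs}
From now on we fix
\[
  \eps=10^{-3},\qquad 3\leq k\leq2\cdot10^{-5}\log n,\qquad K=\binom k2,\qquad\alpha=\frac1{50k^4}.
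\]
Except in the last assertion of Theorem \ref{final}, we assume that $n$ exceeds a large absolute constant. All
implied constants are absolute. Note that
\begin{equation}\label{ksmall}
  2^{21k}\leq n^\eps/2.
\end{equation}

Let $V$ be the disjoint union of $K$ copies $V_{ij}$ of $G$, for $1\leq i<j\leq k$. We call these the
\emph{parts} of $V$. For $i<j$, let $d_{ij}(a,b)=d_{ji}(b,a)$ be the copy of $a^{-1}b$ in $V_{ij}$. A
\emph{column} is an element $g\in G^k$, and its \emph{boundary} is
\[
  \partial g=\{d_{ij}(g_i,g_j)\mid i<j\}.
\]
A set $X\subseteq V$ is \emph{tileable} if it is a disjoint union of boundaries. Thus a difference matrix with
$k$ rows exists exactly when $V$ is tileable. We call $X$ \emph{balanced} if it has equally many elements in
each part, and \emph{dense} if $|V\setminus X|\leq\alpha n$. We identify sets with their indicator vectors in
$\Z^V$.

If the vertices of a $k$-partite graph are labelled by elements of $G$, then an edge joining a label $a$ in
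part $i$ to a label $b$ in part $j$ has a \emph{difference} $d_{ij}(a,b)$. The next lemma follows by
conditioning on all labels but one.
\begin{lem}\label{indep}
Suppose some labels are fixed and the rest are independent and uniformly random. If an edge $e$ has a random
end which is not an end of the edge $f$, then the difference of $e$ is uniform on its part of $V$ and
independent of the difference of $f$.
\end{lem}
In particular, suppose $g$ is uniform among the columns with $v\in\partial g$. Then
$\partial g\setminus\{v\}$ lies in any given dense set with probability at least $1-\alpha$.

Write $A=G/G'$ additively. Let $Q$ be the quotient of $(\Z\oplus A)^K$ by the subgroup
\[
  \{(c,b_j-b_i)_{i<j}\mid c\in\Z,\;b_1,\ldots,b_k\in A\}.
\]
Define a homomorphism $X\mapsto[X]$ from $\Z^V$ to $Q$ by sending the copy of $x$ in $V_{ij}$ to the element
with $(1,xG')$ in coordinate $ij$ and zero elsewhere. We call $X$ \emph{null} if $[X]=0$. Tileable sets are
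null, and null sets are balanced.

\begin{lem}[see \cite{Gallagher}]\label{comm}
Every element of $G'$ is a product of $m=\lceil\log_2n\rceil$ commutators.
\end{lem}
\begin{proof}
By the formula of Frobenius, the number of such expressions for $x\in G'$ is
$n^{2m-1}\sum_\chi\chi(x)\chi(1)^{1-2m}$. The linear characters contribute at least $1$ to the sum. The others
contribute at most $4^{-m}\sum_\chi\chi(1)^2<1$ in absolute value.
\end{proof}

\begin{lem}\label{signed}
Every null set $X$ is a signed sum of $O(|X|\log n)$ boundaries.
\end{lem}
\begin{proof}
Fix $i<j$. For $x\in G$, let $x^*\in\Z^V$ be the copy of $x$ in $V_{ij}$ minus the copy of $1$. Consider the four
columns with $g_i\in\{1,a^{-1}\}$, $g_j\in\{1,b\}$ and all other entries $1$. The alternating sum of their
boundaries is
\begin{equation}\label{four}
  (ab)^*-a^*-b^*.
\end{equation}
Suppose $X$ has $c\geq1$ elements in each part, and let $x_{ij}$ be the product, in any order, of those in
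$V_{ij}$. As $X$ is null, some column $g$ satisfies $x_{ij}\in g_i^{-1}g_jG'$ for all $i<j$. The component of
$X-\partial g-(c-1)\partial(1,\ldots,1)$ on $V_{ij}$ is
\[
  \sum_{x\in X\cap V_{ij}}x^*-(g_i^{-1}g_j)^*.
\]
Using (\ref{four}) $c-1$ times, we replace the sum by $x_{ij}^*$. Since $1^*=0$, a bounded number of uses reduces
$y^*$ to zero for any commutator $y$. By Lemma \ref{comm}, a further $O(\log n)$ uses therefore remove the whole
component. The total is $O(K(c+\log n))$, and $|X|=Kc$.
\end{proof}

The following is a form of the clique exchange used by Keevash \cite{Keevash}.
\begin{lem}\label{exchange}
Suppose $U$ is dense and $v\in\partial g\cap\partial h$. There is a set $T\subseteq U$ with $|T|\leq6k^4$ such
that the vectors $T+\partial g-v$ and $T+\partial h-v$ are both sums of boundaries.
\end{lem}
\begin{proof}
Say $v\in V_{ij}$. After multiplying $h$ on the left by a constant, we have $h_i=g_i$ and $h_j=g_j$. Choose a
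prime $p$ with $k\leq p\leq2k$. The edges of the complete $k$-partite graph with parts $\F_p$ are partitioned by
the $k$-cliques $(a+bl)_{l=1}^k$, where $a,b\in\F_p$. By permuting each part, we can make any given $k$-clique a
member of such a partition.

Take $k$-cliques $C_0,C_1,C_2,C_3$ which share an edge $e$ between parts $i$ and $j$, and have no other vertices
in common. For $t=1,2,3$, extend $C_{t-1}\cup C_t$ to a copy $\Gamma_t$ of the above graph, using new vertices.
Label $C_0$ by $g$ and $C_3$ by $h$, and label the other vertices at random. Let $E$ be the set of edges of
$\Gamma_1\cup\Gamma_2\cup\Gamma_3$ outside $C_0\cup C_3$, so $|E|\leq3Kp^2\leq6k^4$. The edge sets
$\Gamma_t\setminus C_t$ partition $E\cup(C_0\setminus\{e\})$, and the edge sets $\Gamma_t\setminus C_{t-1}$
partition $E\cup(C_3\setminus\{e\})$. Each of these six sets can be partitioned into $k$-cliques. It therefore
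suffices that the differences of the edges in $E$ be distinct and lie in $U$.

Every edge of $E$ has a random end, and no random vertex has two fixed neighbours in the same part. So Lemma
\ref{indep} applies, in some order, to any two edges of $E$ between the same parts. The probability of failure
is at most $6k^4\alpha+36k^8/n<1$.
\end{proof}

\begin{cor}\label{single}
Suppose $X$ is null, $U\subseteq V\setminus X$ and $|V\setminus U|+|X|(\log n)^8\leq\alpha n$. There is a set
$T\subseteq U$ with $|T|\leq|X|(\log n)^8$ such that $T$ and $T\cup X$ are both tileable.
\end{cor}
\begin{proof}
By Lemma \ref{signed}, there is a multiset $N$ of size $O(K|X|\log n)$ such that $N$ and $N+X$ are sums of
boundaries. Starting with $T=\emptyset$, we maintain the property that $N+T$ and $N+T+X$ are sums of boundaries.
If $v\in N$, then each sum has a term containing $v$. Apply Lemma \ref{exchange} to these two terms and the
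dense set $U\setminus T$. This lets us delete one copy of $v$ from $N$, while adding at most $6k^4$ new elements
of $U$ to $T$. We repeat this until $N$ is empty.
\end{proof}

To treat all null subsets of a given set at once, we need an efficient presentation of $Q$.
\begin{lem}\label{present}
There are a set $\Sigma$, a homomorphism $\pi:\Z^\Sigma\to Q$ and a set $\mathcal R\subseteq\ker\pi$ with the
following properties.
\begin{enumerate}
\item[(a)] The sets $\Sigma$ and $\mathcal R$ have size $(\log n)^{O(1)}$, and the vectors in $\mathcal R$ have
entries in $[-2,2]$.
\item[(b)] For each $v\in V$ there is a vector $z(v)\in\{0,1\}^\Sigma$ with $\pi(z(v))=[v]$.
\item[(c)] If $M\geq1$, each $z\in\ker\pi$ with entries in $[-M,M]$ is an integer combination of $\mathcal R$
with coefficients in $[-6M,6M]$.
\item[(d)] For each $\sigma\in\Sigma$ and each choice of sign, every dense set contains a set $Y$ with
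$|Y|\leq5K$ and $[Y]=\pm\pi(\sigma)$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $A=\bigoplus_a\langle e_a\rangle$, where $e_a$ has order $n_a\geq2$, and let $l_a=\lfloor\log_2n_a\rfloor$.
Let $\Sigma$ consist of symbols $u_{ij}$ and $y_{ij}^{a,r}$, for $0\leq r\leq l_a$. The map $\pi$ sends them to
$(1,0)$ and $(0,2^re_a)$ in coordinate $ij$. Let $\mathcal R$ consist of all vectors of the four types
\[
  \sum_{i<j}u_{ij},\qquad
  \sum_{j:\,j<i}y_{ji}^{a,r}-\sum_{j:\,j>i}y_{ij}^{a,r},\qquad
  \sum_r\beta_{a,r}y_{ij}^{a,r},\qquad
  2y_{ij}^{a,r}-y_{ij}^{a,r+1},
\]
where $n_a=\sum_r\beta_{a,r}2^r$ is the binary expansion. Then (a) is clear, and (b) follows by binary expansion.

For (c), let $(c,b_j-b_i)_{i<j}$ be the image of $z$ in $(\Z\oplus A)^K$. Subtract $c$ times the first vector,
and subtract vectors of the second type according to the binary digits of the $b_i$. The image is now zero, and
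the entries lie in $[-2M,2M]$. Fix $i$, $j$ and $a$, and let $z_r$ be the coefficient of $y_{ij}^{a,r}$. We have
$\sum_rz_r2^r=tn_a$ for an integer $t$ with $|t|\leq4M$. After subtracting $t$ times the vector of the third
type, we have $\sum_rz_r2^r=0$ and $|z_r|\leq6M$. What remains is the combination of vectors of the fourth type
with coefficients $2^{-r-1}\sum_{s\leq r}z_s2^s$. These are integers in $[-6M,6M]$.

For (d), add $(4,0)$ in every coordinate to represent $\pm\pi(\sigma)$ by $(c_{ij},x_{ij}G')_{i<j}$ with
$3\leq c_{ij}\leq5$. In each $V_{ij}$, choose uniformly a sequence of $c_{ij}$ elements with product $x_{ij}$.
Its terms are uniform and pairwise independent. So the chosen elements are distinct and lie in the given dense
set, except with probability at most $5\alpha+10K/n<1$.
\end{proof}

We will route the symbols of $\Sigma$ through the networks of Bene\v s. The use of a sparse template to combine
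small absorbers goes back to Montgomery \cite{Montgomery}, and was applied to groups in \cite{MP}.
\begin{lem}[\cite{Benes}; see \cite{Leighton} Section 3.2]\label{benes}
If $t\geq2$ is a power of $2$, there is an acyclic digraph with $t$ sources, $t$ sinks and $O(t\log t)$
vertices, with all indegrees and outdegrees at most $2$, in which every bijection from the sources to the sinks
is realised by vertex-disjoint paths.
\end{lem}

\begin{prop}\label{omni}
Suppose $|V\setminus U|\leq\alpha n/2$, and $R\subseteq U$ has size at most $n^{1-\eps/5}$. There is a set
$S\subseteq U\setminus R$ with $|S|\leq|R|(\log n)^{O(1)}$ such that $S\cup X$ is tileable for every null set
$X\subseteq R$.
\end{prop}
\begin{proof}
We may assume $R$ is nonempty. We first build a digraph, starting with some \emph{terminals}, each carrying a
vector in $\Z^\Sigma$. There is one terminal for each $v\in R$, carrying $z(v)$. For each $z\in\mathcal R$ there
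are also $6|R|$ terminals carrying $z$, and $6|R|$ carrying $-z$. For each $\sigma\in\Sigma$ add a network from
Lemma \ref{benes}, with $t$ between two and four times the number of terminals. A terminal carrying $z$ sends
$z_\sigma$ arcs to sources of this network if $z_\sigma>0$, and receives $-z_\sigma$ arcs from its sinks if
$z_\sigma<0$. No source or sink is used twice. These arcs, and those of the network, have \emph{type} $\sigma$.

Using Lemma \ref{present}(d), give each arc of type $\sigma$ two subsets of $U\setminus R$, called
\emph{tokens}. One sits at its tail and has image $-\pi(\sigma)$ in $Q$. The other sits at its head and has image
$\pi(\sigma)$. We choose all tokens to be disjoint, and let $S_0$ be their union. Let $\mathcal F$ consist of the
following sets:
\begin{enumerate}
\item[(i)] for each arc, the union of its two tokens;
\item[(ii)] for each vertex of a network, each arc into it and each arc out of it, the union of the two tokens
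which these arcs have at that vertex;
\item[(iii)] for each terminal, the union of the tokens at it, together with $v$ if it is the terminal of
$v\in R$.
\end{enumerate}
All these sets are null, because the images of the tokens at a terminal carrying $z$ sum to $-\pi(z)$. Their
total size is at most $|R|(\log n)^{O(1)}$. Using Corollary \ref{single}, choose disjoint sets
$T_Y\subseteq U\setminus(R\cup S_0)$, for $Y\in\mathcal F$, such that $T_Y$ and $T_Y\cup Y$ are tileable. Let $S$
be the union of $S_0$ and all the $T_Y$. Only $|R|(\log n)^{O(1)}<\alpha n/2$ elements are ever used, so the
density hypotheses hold at each choice.

Now suppose $X\subseteq R$ is null. Then $\sum_{v\in X}z(v)$ lies in $\ker\pi$ and has entries in $[0,|R|]$. By
Lemma \ref{present}(c), we can select the terminals of $X$ and some terminals coming from $\mathcal R$ so that
the selected vectors sum to zero. In each network the selected terminals are then joined to equally many sources
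and sinks. Connect these sources and sinks by vertex-disjoint paths, and extend the paths to the terminals.
Take the sets (iii) at the selected terminals, the sets (ii) along the paths, and the sets (i) for the arcs on no
path. These partition $S_0\cup X$. We tile $T_Y\cup Y$ for each $Y$ in this partition, and $T_Y$ for every other
$Y\in\mathcal F$.
\end{proof}

Next we choose $R$ so that it can be used to cover any small set.
\begin{prop}\label{reserve}
Suppose $|V\setminus U|\leq\alpha n/2$. There is a balanced set $R\subseteq U$ with $|R|\leq n^{1-\eps/5}$ such
that, whenever $W\subseteq V\setminus R$ and $|W|\leq n^{1-\eps/2}$, the set $W\cup R'$ is tileable for some
$R'\subseteq R$.
\end{prop}
\begin{proof}
Put $w=n^{1-\eps/2}$, $a=\lceil n^{\eps/4}\rceil$ and $m=\lceil200w\log n\rceil$. A \emph{book} of type $ij$
consists of $a$ candidates for each of the entries $g_i$ and $g_j$, and one candidate for every other entry. It
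determines $a^2$ columns. Its \emph{support} is the set of elements of their boundaries outside $V_{ij}$, and has
size at most $K+2ka$. Choose $m$ books of each type in sequence, with all candidates independent and uniform.
The supports have total size at most $n^{1-\eps/4}(\log n)^{O(1)}$.

Call a column $g$ in a book of type $ij$ \emph{usable} if $\partial g\setminus V_{ij}$ lies in $U$ and avoids the
supports of all earlier books. Let $R$ be the union of these sets $\partial g\setminus V_{ij}$ over all usable
columns, padded with as few elements of $U$ as possible to make it balanced. Then $|R|\leq n^{1-\eps/5}$, and
different books contribute disjoint subsets of $R$.

Fix $W'\subseteq V_{ij}$ of size $s$, where $1\leq s\leq w$. Consider a book of type $ij$, and condition on all
earlier books. Let $Y$ count its usable columns whose boundary meets $W'$, and put $\lambda=a^2s/n\geq s/w$.
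Lemma \ref{indep} gives $\E Y\geq\lambda/2$ and $\E Y^2\leq\lambda+\lambda^2$, so
\[
  \Pr(Y>0)\geq\frac{(\E Y)^2}{\E Y^2}\geq\frac{\lambda}{4(1+\lambda)}\geq\frac s{8w}.
\]
The number of books of type $ij$ with $Y>0$ therefore dominates a binomial variable with mean at least
$25s\log n$. By the Chernoff bound, it is less than $s$ with probability at most $n^{-3s}$. There are at most
$Kn^s$ choices of $W'$ for each $s$, so we can fix the books so that this never happens.

Given $W$, the marriage theorem now assigns distinct books to its elements, so that each $v\in W\cap V_{ij}$
receives a book of type $ij$ with a usable column $g$ satisfying $v\in\partial g$. The boundaries of these
columns form the required tiling.
\end{proof}

These two propositions give our reduction.
\begin{thm}\label{reduction}
Suppose every dense balanced set has a tileable subset which omits at most $n^{1-\eps/2}$ of its elements. Then
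every null set $U$ with $|V\setminus U|\leq\alpha n/2$ is tileable.
\end{thm}
\begin{proof}
Choose $R$ by Proposition \ref{reserve} and $S$ by Proposition \ref{omni}. Taking $X=\emptyset$ shows that $S$ is
tileable. So $U\setminus(R\cup S)$ is dense and balanced, and can be written as $U'\amalg W$, with $U'$ tileable
and $|W|\leq n^{1-\eps/2}$. Choose $R'\subseteq R$ with $W\cup R'$ tileable, and let $X=R\setminus R'$. Then
\[
  U=U'\amalg(W\cup R')\amalg S\amalg X.
\]
Since $U$ and the first three sets on the right are null, so is $X$. Hence $S\cup X$ is tileable, and so is $U$.
\end{proof}

\section{Fractional Tiling Results}\label{sec:round}
We will use two standard inequalities, due to McDiarmid and Freedman.
\begin{lem}[\cite{McDiarmid,Freedman}]\label{conc}
Let $\lambda>0$.
\begin{enumerate}
\item[(a)] If $Z$ is a function of $m$ independent variables, and changing one variable changes $Z$ by at most
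$b$, then $\Pr(|Z-\E Z|\geq\lambda)\leq2\exp(-2\lambda^2/(mb^2))$.
\item[(b)] Suppose a martingale starts at $0$, has increments of absolute value at most $b$, and has conditional
variances which always sum to at most $s$. The probability that its absolute value ever reaches $\lambda$ is at
most $2\exp(-\lambda^2/(2s+2b\lambda))$.
\end{enumerate}
\end{lem}
Put $L=n^{40\eps}$ and $B=n^{2\eps}$, and let $[k]=\{1,\ldots,k\}$. A \emph{weighting} is a function
$\mu:G^k\to[0,\infty)$. Its \emph{mass} $|\mu|$ is the sum of its values. Its \emph{load} $\mu(v)$ at $v\in V$ is
the total weight of the columns whose boundary contains $v$. The loads on any one part sum to $|\mu|$.

For $J\subseteq[k]$ and $a\in G^J$, let $\mu[a]$ be the total weight of the columns extending $a$. When a row
$i\notin J$ has been specified, $\mu[a,h]$ refers to the extension of $a$ by the entry $h$ in row $i$. We call
$\mu$ \emph{spread} if
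\begin{equation}\label{spread}
  \mu[a,h]\leq\mu[a]/L
\end{equation}
for all $i$, $J$, $a$ and $h$. It is enough to check this for $J=[k]\setminus\{i\}$, as the other cases follow by
summation. Nonnegative combinations of spread weightings are spread.

We say that a function $x:V\to[0,\infty)$ is \emph{$(\mu,\zeta)$-regular} if
\begin{equation}\label{regular}
  \sum_{h\in G}\frac{\mu[a,h]}{\mu[a]}\prod_{j\in J}x(d_{ji}(a_j,h))=1\pm\zeta
\end{equation}
whenever $i\notin J$, $a\in G^J$ and $\mu[a]>0$. Here $1\pm\zeta$ denotes a number in $[1-\zeta,1+\zeta]$. Define
\[
  \mu^x(g)=\mu(g)\prod_{v\in\partial g}x(v).
\]
\begin{lem}\label{chain}
Suppose $x$ is $(\mu,\zeta)$-regular and $k\zeta\leq1/2$. For all $J\subseteq[k]$ and $a\in G^J$,
\[
  \mu^x[a]=(1\pm2k\zeta)\,\mu[a]\prod_{i,j\in J,\;i<j}x(d_{ij}(a_i,a_j)).
\]
In particular $|\mu^x|=(1\pm2k\zeta)|\mu|$ and $\mu^x(v)=(1\pm2k\zeta)x(v)\mu(v)$.
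\end{lem}
\begin{proof}
For $J=[k]$ the formula is exact. Using $\mu^x[a]=\sum_h\mu^x[a,h]$ and (\ref{regular}), downward induction on
$|J|$ proves it with a factor between $(1-\zeta)^{k-|J|}$ and $(1+\zeta)^{k-|J|}$. The last two claims follow
from the cases $|J|=0$ and $|J|=2$.
\end{proof}

The next result turns a sequence of weightings into disjoint boundaries. Its hypothesis (\ref{cost}) allows a
column to use nearly exhausted elements of $V$, provided that each row is involved in only a few of them.
\begin{prop}\label{round}
Let $\mu_1,\mu_2,\ldots$ be a sequence of at most $n$ spread weightings, and suppose the numbers
$p_t(v)=1-\sum_{s\leq t}\mu_s(v)$ are all positive. Suppose also that
\begin{equation}\label{cost}
  \prod_{j:\,j\neq i}p_t(d_{ij}(g_i,g_j))\geq1/B\qquad\text{whenever }i\in[k]\text{ and }\mu_t(g)>0.
\end{equation}
Then there are at least $(1-n^{-\eps})\sum_t|\mu_t|$ columns with disjoint boundaries, each of which has positive
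weight in some $\mu_t$.
\end{prop}
\begin{proof}
Split each weighting into equal consecutive pieces of mass at most $n^{-2}$, and renumber. Condition
(\ref{cost}) persists, and there are still at most $n$ weightings up to scalar multiples. By (\ref{cost}), we have
$p_t(v)\geq1/B$ for all $t$ and $v$. Put $\zeta=n^{-2\eps}$ and $\beta_t(v)=\mu_t(v)/p_{t-1}(v)$, so that
\[
  p_t(v)=p_{t-1}(v)(1-\beta_t(v)),\qquad\beta_t(v)\leq B\mu_t(v)\leq Bn^{-2}.
\]

We construct random sets $V=U_0\supseteq U_1\supseteq\cdots$. Let $x_t$ equal $1/p_t$ on $U_t$ and zero elsewhere.
At step $t$, write $x=x_{t-1}$. If $x$ is not $(\mu_t,\zeta)$-regular, the process halts. Otherwise we perform at
most one of the following actions. For each column $g$, with probability $(1-2k\zeta)\mu_t^x(g)$ we select $g$ and
remove $\partial g$. By Lemma \ref{chain}, this removes a given $v\in U_{t-1}$ with probability at most
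$\beta_t(v)$. For each $v\in U_{t-1}$ there is also the action of removing $v$ alone, whose probability is chosen
to bring the total for $v$ to exactly $\beta_t(v)$. The probabilities of all actions sum to at most
$\sum_v\beta_t(v)\leq KBn^{-2}<1$, so the step is well defined. The selected columns have disjoint boundaries,
because $\mu_t^x(g)=0$ unless $\partial g\subseteq U_{t-1}$.

Suppose $u$ and $v$ lie in the parts indexed by $\{i,j\}$ and $\{i,l\}$, where $j\neq l$. Given the other entries
of $g$, the condition $v\in\partial g$ determines $g_l$. So by (\ref{spread}), the columns whose boundary contains
both $u$ and $v$ have total $\mu_t$-weight at most $\mu_t(u)/L$. Lemma \ref{chain}, with $J=\{i,j,l\}$, now gives
\begin{equation}\label{pair}
  \Pr(u\text{ and }v\text{ are both removed at step }t\mid U_{t-1})\leq B^3\mu_t(u)/L.
\end{equation}
The same bound holds for $\beta_t(u)\beta_t(v)$.

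We claim that the process halts with probability at most $1/n$. Fix one of the original weightings $\mu$, and fix
$i$, $J$ and $a$ as in (\ref{regular}). We consider times $t$ up to the last piece of $\mu$. For each $h$ with
$\pi_h=\mu[a,h]/\mu[a]>0$, put
\[
  E_h=\{d_{ji}(a_j,h)\mid j\in J\},\qquad w_t(h)=\prod_{v\in E_h}p_t(v)^{-1}.
\]
The sets $E_h$ are disjoint, $\pi_h\leq1/L$ by (\ref{spread}), and $w_t(h)\leq B$ by (\ref{cost}). The left side of
(\ref{regular}) for $x_t$ is
\[
  Z_t=\sum_{h:\,E_h\subseteq U_t}\pi_hw_t(h).
\]
We have $Z_0=1$, and we keep $Z_t$ constant once the process has halted.

Suppose step $t$ is performed and $E_h\subseteq U_{t-1}$. By the Bonferroni inequalities and (\ref{pair}), the
conditional probability that $E_h\subseteq U_t$ differs from
\[
  \prod_{v\in E_h}(1-\beta_t(v))=\frac{w_{t-1}(h)}{w_t(h)}
\]
by at most $kB^3L^{-1}\sum_{u\in E_h}\mu_t(u)$. Write $\E_t$ for expectation conditional on the steps before $t$.
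Since $\sum_t\mu_t(u)\leq1$, we obtain
\[
  \sum_t|\E_tZ_t-Z_{t-1}|\leq k^2B^4/L\leq\zeta/2.
\]
Let $\Delta_t$ be the sum of $\pi_hw_t(h)$ over those $h$ with $E_h\subseteq U_{t-1}$ but $E_h\not\subseteq U_t$.
Then $Z_t-\E_tZ_t=\E_t\Delta_t-\Delta_t$. A step removes at most one element from each part, so
$0\leq\Delta_t\leq kB/L$. Also
\[
  \sum_t\E_t\Delta_t\leq B\sum_h\pi_h\sum_{v\in E_h}\sum_t\beta_t(v)\leq kB^2.
\]
Thus the martingale with increments $Z_t-\E_tZ_t$ satisfies Lemma \ref{conc}(b) with $b=kB/L$ and $s=k^2B^3/L$.
The probability that $|Z_t-1|$ ever exceeds $\zeta$ is therefore at most
\[
  2\exp\left(-\frac{\zeta^2L}{16k^2B^3}\right)=2\exp\left(-\frac{n^{30\eps}}{16k^2}\right).
\]
There are at most $nk(n+1)^k=\exp(O(\log^2n))$ choices of $\mu$, $i$, $J$ and $a$, which proves the claim.

By Lemma \ref{chain}, step $t$, if performed, selects a column with probability at least $(1-2k\zeta)^2|\mu_t|$.
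So the expected number of selected columns is at least $(1-1/n)(1-2k\zeta)^2\sum_t|\mu_t|$, and the result follows.
\end{proof}

Small errors in the loads will be corrected by the following lemma, which plays the role of regularity boosting
in \cite{GKLO,Keevash}.
\begin{lem}\label{correct}
Suppose $U$ is dense, and $f:U\to\mathbb R$ has the same sum on each part and satisfies $|f-1/2|\leq1/(20K)$. Then
some spread weighting has load $f$ on $U$ and load zero elsewhere.
\end{lem}
\begin{proof}
Let $\mathcal C$ be the set of columns with boundary in $U$. Let $\mathcal B$ be the space of real functions on
$V$ which vanish outside $U$ and have the same mean on each part, with the supremum norm. For
$\phi\in\mathcal B$ with mean $\bar\phi$, give each column $g$ the signed weight
\[
  \mu_\phi(g)=n^{1-k}\Bigl(\sum_{v\in\partial g}\phi(v)-(K-1)\bar\phi\Bigr).
\]
Each $v$ lies in the boundary of $n^{k-1}$ columns, so Lemma \ref{indep} shows that $\mu_\phi$ has load $\phi$.
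Let $\Phi(\phi)\in\mathcal B$ be the load of the restriction of $\mu_\phi$ to $\mathcal C$. For $v\in U$, this
restriction loses at most a proportion $\alpha$ of the columns whose boundary contains $v$. Hence
$\|\Phi(\phi)-\phi\|\leq2K\alpha\|\phi\|$. As $2K\alpha\leq1/20$, the linear map $\Phi$ has an inverse of norm at
most $2$.

Give every column in $\mathcal C$ weight $n^{1-k}/2$. The resulting load $f_0\in\mathcal B$ is within $\alpha/2$
of $1/2$ on $U$. Now add $\mu_\phi$ on $\mathcal C$, where $\phi=\Phi^{-1}(f-f_0)$. The load becomes $f$. Since
$2K\|\phi\|\leq1/5+2K\alpha\leq1/4$, all weights on $\mathcal C$ lie between $n^{1-k}/4$ and $3n^{1-k}/4$. Any one
entry of a column in $\mathcal C$ has at least $(1-\alpha)n$ values which keep the column in $\mathcal C$. So the
weighting is spread.
\end{proof}

\section{Difference Matrices over Large Groups}\label{sec:approx}
In this section we verify the hypothesis of Theorem \ref{reduction}. Fix a dense balanced set $U\subseteq V$.

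Choose a prime $q$ with $n^\eps\leq q\leq2n^\eps$. Let $F=\F_{q^2}$, and let $\Tr(a)=a+a^q$ be the trace to $\F_q$,
whose elements we identify with $0,1,\ldots,q-1$. Choose distinct elements $t_1,\ldots,t_k\in F$ with
$t_i^{q+1}=1$. For $i<j$, the \emph{$ij$-level} of $(a,b)\in F^2$ is
\[
  \Tr\left(\frac{a-b}{t_i-t_j}\right).
\]
There are $q^3$ pairs at each level.
\begin{lem}\label{trace}
Let $s\in\F_q$ and $I\subseteq[k]$. Put $e_i=0$ for $i\in I$, and $e_i=1$ otherwise. There is a set
$\mathcal Z(s,I)\subseteq F^k$ such that, for all $i<j$, the map $z\mapsto(z_i,z_j)$ is a bijection from
$\mathcal Z(s,I)$ to the pairs of $ij$-level $s+e_i+e_j$.
\end{lem}
\begin{proof}
Take the $q^3$ vectors given by $z_i=a+(b+e_i)t_i$, where $a,b\in F$ and $\Tr(b)=s$. Any two coordinates determine
$a$ and $b$. If $u=t_i/(t_i-t_j)$, then
\[
  u^q=\frac{t_i^{-1}}{t_i^{-1}-t_j^{-1}}=\frac{t_j}{t_j-t_i}=1-u.
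\]
So $u$ and $1-u$ both have trace $1$. Therefore
\[
  \frac{z_i-z_j}{t_i-t_j}=b+e_iu+e_j(1-u)
\]
has trace $s+e_i+e_j$.
\end{proof}

We transfer this structure to $G$ by random labelling. Put
\[
  M=\lceil n^{1/20}\rceil,\qquad N=q^2M\leq n^{1/10},\qquad m=\lfloor n/N^2\rfloor,\qquad\rho=1/e.
\]
A \emph{grid} is a complete $k$-partite graph whose parts are copies of $F\times[M]$, with vertices labelled by
elements of $G$. The \emph{level} of an edge between parts $i<j$ is the $ij$-level of the first coordinates of its
ends. We take $m$ grids, with all labels independent and uniform. Let $P$ be the set of elements of $V$ which are
the difference of exactly one edge, among all the edges of all these grids.

\begin{lem}\label{poisson}
Fix $E\subseteq V$ with $|E|\leq KN^2$, and let $m'\in\{m-1,m\}$. For $v\in E$, count the edges with difference $v$
in $m'$ random grids. The joint distribution of these counts is within total variation distance $n^{-1/3}$ of that
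of independent Poisson variables with mean $1$.
\end{lem}
\begin{proof}
Let $Y=(Y_v)_{v\in E}$ be the vector of counts in one grid. Put $H=\sum_vY_v$ and $\theta=|E|N^2/n$. By Lemma
\ref{indep},
\begin{equation}\label{moments}
  \E Y_v=N^2/n\qquad\text{and}\qquad\E\,H(H-1)\leq\theta^2.
\end{equation}
The probability that $Y$ is the unit vector at $v$ is $N^2/n-\E(Y_v1_{H\geq2})$, and these error terms sum to
$\E(H1_{H\geq2})\leq\theta^2$. So (\ref{moments}) determines the distribution of $Y$ to within $O(\theta^2)$ in
total variation. Independent Poisson variables with mean $N^2/n$ also satisfy (\ref{moments}). Adding $m'$
independent copies gives an error $O(m\theta^2)=O(K^2N^6/n)$. Changing the Poisson means from $m'N^2/n$ to $1$
contributes at most $2\theta$ more.
\end{proof}

Let $y:V\to[0,3]$ equal $1/\rho$ on $U\cap P$ and zero elsewhere. For $I\subseteq[k]$, define $y_I:V\to[0,3]$ as
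follows. On the parts $V_{ij}$ with $i,j\in I$, it equals $1/(1-\rho)$ on $U\setminus P$ and zero elsewhere. On the
other parts it agrees with $y$.

Let $\nu$ be the uniform probability distribution on $G^k$. For a grid $\gamma$ and $z\in F^k$, let
$\nu_{\gamma,z}$ be the distribution of the column whose entries are independent, with entry $i$ the label of a
uniform vertex of $\{z_i\}\times[M]$ in part $i$ of $\gamma$. Call $\gamma$ \emph{sound} if its edges have distinct
differences and $y$ is $(\nu_{\gamma,z},3\alpha)$-regular for every $z\in F^k$. The labels in each part of a sound
grid are distinct.

\begin{lem}\label{sound}
We can choose the grids so that $y_I$ is $(\nu,3\alpha)$-regular for all $I\subseteq[k]$, and at most $4n^{-1/3}m$
grids are not sound.
\end{lem}
\begin{proof}
Fix $I$, $i$, $J$ and $a$, and consider
\[
  Z=\frac1n\sum_{h\in G}\prod_{j\in J}y_I(d_{ji}(a_j,h)).
\]
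For at least $(1-\alpha)n$ values of $h$, all the arguments lie in $U$. For these $h$, the product has expectation
$1\pm3^kn^{-1/3}$ by Lemma \ref{poisson}, since a Poisson variable with mean $1$ equals $1$ with probability $\rho$.
For other $h$ the product is zero. So $\E Z=1\pm2\alpha$. Relabelling one grid changes the membership in $P$ of at
most $2N^2$ elements of each part, and hence changes $Z$ by at most $2kN^23^k/n$. By Lemma \ref{conc}(a) and
(\ref{ksmall}),
\[
  \Pr(|Z-\E Z|\geq\alpha)\leq2\exp\left(-\frac{\alpha^2n}{2k^2N^29^k}\right)\leq\exp(-n^{1/2}).
\]
There are $\exp(O(\log^2n))$ choices of $I$, $i$, $J$ and $a$, so the first assertion holds with probability
$1-o(1)$.

Now consider one grid $\gamma$. By Lemma \ref{indep}, two of its edges have the same difference with probability at
most $KN^4/n$. A \emph{test} consists of a set $\{z_i\}\times[M]$ in some part $i$, a set
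$J\subseteq[k]\setminus\{i\}$, and one vertex in each part $j\in J$. There are $\exp(O(\log^2n))$ tests. In a given
test, let $M_1$ count the vertices of $\{z_i\}\times[M]$ whose edges to the chosen vertices all have differences
in $U$. Let $M_2$ count those for which these differences all lie in $U\cap P$. When $\gamma$ has distinct
differences, it is sound provided that $M_2=(1\pm3\alpha)\rho^{|J|}M$ in every test.

Conditioning on the labels of the chosen vertices and applying Lemma \ref{conc}(a), we get $M_1\geq(1-2\alpha)M$,
except with probability at most $2\exp(-2\alpha^2M)$. Condition on a labelling of $\gamma$ which has distinct
differences and satisfies this bound in every test. A difference of $\gamma$ lies in $P$ exactly when it occurs in
none of the other grids. By Lemma \ref{poisson}, at a total cost of $n^{-1/3}$ in probability we may treat all these
events as independent, each with probability $\rho$. Then $M_2$ is binomial with parameters $M_1$ and $\rho^{|J|}$.
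It is within $\alpha\rho^{|J|}M$ of its mean, except with probability at most
$2\exp(-2\alpha^2\rho^{2k}M)\leq\exp(-n^{1/30})$.

Summing over the tests, we see that $\gamma$ fails to be sound with probability at most $2n^{-1/3}$. By Markov's
inequality, the second assertion holds with probability at least $1/2$.
\end{proof}

Fix such grids. We partition $U$ into \emph{classes}. The first class is $C_0=U\setminus P$. For each grid $\gamma$
and level $s$, the class $C(\gamma,s)$ consists of the elements of $U\cap P$ whose unique edge lies in $\gamma$ and
has level $s$. We order the classes by putting $C_0$ first, and then taking the grids one at a time, each in order
of increasing level.

The \emph{active} classes are $C_0$ and the classes $C(\gamma,s)$ with $\gamma$ sound and $s\leq q-3$. The
\emph{helpers} of $C_0$ are all the other classes. The helpers of an active class $C(\gamma,s)$ are
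$C(\gamma,s+1)$ and $C(\gamma,s+2)$. Thus each class helps at most three active classes, all of which precede it.

Consider the weightings $\nu^{y_I}$, and the weightings $\nu_{\gamma,z}^y$ with $\gamma$ sound. For each of these,
(\ref{regular}) shows that the weight of a column is at most $2\cdot3^k/M\leq1/L$ times the total weight of the
columns agreeing with it outside a given row. So they are spread. We define their \emph{nominal loads} at $v$ to be
$y_I(v)\nu(v)$ and $y(v)\nu_{\gamma,z}(v)$ respectively, and extend this definition linearly to nonnegative
combinations. By Lemma \ref{chain},
\begin{equation}\label{nominal}
  \text{load}=(1\pm6k\alpha)\times\text{nominal load}.
\end{equation}

\begin{lem}\label{class}
Let $C$ be an active class, let $2\leq\kappa\leq k$, and put $\delta=\binom\kappa2/K$. Some nonnegative combination
$\mu_{C,\kappa}$ of the above weightings has the following properties.
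\begin{enumerate}
\item[(a)] Its nominal load is $1$ on $C$, is a constant not exceeding $2(1-\delta)/\delta$ on each helper of $C$,
and is zero elsewhere.
\item[(b)] If $\mu_{C,\kappa}(g)>0$ and $i\in[k]$, then $d_{ij}(g_i,g_j)\in C$ for at most $\kappa-1$ values of $j$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\E_I$ denote the average over all subsets $I\subseteq[k]$ of size $\kappa$. A given pair lies in a proportion
$\delta$ of them. For $C=C_0$, take
\[
  \mu_{C,\kappa}=\frac{(1-\rho)n}\delta\,\E_I\,\nu^{y_I}.
\]
As $\nu(v)=1/n$, the nominal load is $1$ on $C_0$ and $(e-1)(1-\delta)/\delta$ on $U\cap P$. For $C=C(\gamma,s)$, take
\[
  \mu_{C,\kappa}=\frac{\rho M^2}\delta\,\E_I\sum_{z\in\mathcal Z(s,I)}\nu_{\gamma,z}^y.
\]
The load of $\nu_{\gamma,z}$ on $V_{ij}$ is $M^{-2}$ at the differences of the edges between $\{z_i\}\times[M]$ and
$\{z_j\}\times[M]$, and zero elsewhere. So by Lemma \ref{trace}, for $l=0,1,2$ the nominal load on
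$C(\gamma,s+l)\cap V_{ij}$ is $1/\delta$ times the proportion of sets $I$ with $e_i+e_j=l$. These proportions do not
depend on $i$ and $j$. They sum to $1$, and the first is $\delta$. This proves (a). In both cases, a column arising
from $I$ has $d_{ij}(g_i,g_j)\in C$ only if $i,j\in I$, which proves (b).
\end{proof}

We now arrange these weightings so that, as a class runs out, the columns use fewer and fewer of its elements.
\begin{prop}\label{approx}
The set $U$ has a tileable subset which omits at most $n^{1-\eps/2}$ of its elements.
\end{prop}
\begin{proof}
Let $D=\lceil\eps\log_2n\rceil$. For $21\leq r\leq D$, put $\kappa_r=\max(2,\lfloor k/r\rfloor)$. Then
$\kappa_r\geq k/(2r)$, and
\begin{equation}\label{kappa}
  \binom{\kappa_r}2\geq\frac K{8r^2},\qquad r(\kappa_r-1)\leq D+k.
\end{equation}
For each active class $C$, put $\lambda_{C,r}=2^{-r}\mu_{C,\kappa_r}$. For any class $C$, let $h_C$ be the total
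nominal load which each of its elements receives from these weightings through $C$ being a helper. By Lemma
\ref{class}(a) and (\ref{kappa}),
\[
  h_C\leq3\sum_{r\geq21}16r^22^{-r}<\frac14.
\]
For active $C$ we also put $\lambda_{C,20}=(1/2-h_C-2^{-20})\mu_{C,k}$, which has no load outside $C$. List the
weightings $\lambda_{C,r}$ in the order of the classes, and for each class in order of increasing $r$.

For $v\in U$, write the total nominal load of this list as $1/2-\sigma(v)$. Then $\sigma(v)=2^{-D}$ on the active
classes, and $1/4\leq\sigma(v)\leq1/2$ on the others. The inactive classes contain at most $(2/q+4n^{-1/3})mN^2$
elements of each part. So the sum $\sigma_{ij}$ of $\sigma$ over $U\cap V_{ij}$ is at most $4n^{1-\eps}$. Let
$\sigma^*$ be the largest of these sums, and let $u\geq n/2$ be the common size of the sets $U\cap V_{ij}$. Define
\[
  \sigma'(v)=\sigma(v)+\frac{\sigma^*-\sigma_{ij}}u,\qquad
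  f(v)=1-\sigma'(v)-\sum_{C,r}\lambda_{C,r}(v)\qquad\text{for }v\in U\cap V_{ij}.
\]
The function $f$ has the same sum on each part. By (\ref{nominal}),
\[
  |f-1/2|\leq3k\alpha+8n^{-\eps}\leq1/(20K).
\]
Lemma \ref{correct} gives a spread weighting $\lambda_0$ with load $f$, which we place at the front of the list.
The list now has at most $1+(1+mq)D\leq n$ terms. Its total load is $1-\sigma'$ on $U$ and zero elsewhere, so its
total mass is $u-\sigma^*$.

It remains to check (\ref{cost}). After any term of the list, the number $p_t(v)$ for $v\in U$ equals $\sigma'(v)$
plus the load of the later terms. Let $\tau_t(v)$ be the nominal load of the terms $\lambda_{C,r}$ so far. Then
(\ref{nominal}) gives
\[
  p_t(v)\geq\tfrac12\left(\tfrac12-\tau_t(v)\right)>0.
\]
After $\lambda_0$, this bound is $1/4$. After $\lambda_{C,r}$, it is $2^{-r-1}$ on $C$. On each helper of $C$ it is
at least $1/8$, because that class has so far been used only as a helper. Hence the product in (\ref{cost}) is at
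least $2^{-21k}$ for $\lambda_0$ and $\lambda_{C,20}$. For $\lambda_{C,r}$ with $r\geq21$, Lemma \ref{class}(b) and
(\ref{kappa}) show that it is at least
\[
  2^{-(r+1)(\kappa_r-1)}8^{-k}\geq2^{-D-5k}.
\]
By (\ref{ksmall}), both bounds are at least $n^{-2\eps}=1/B$.

Proposition \ref{round} now gives at least $(1-n^{-\eps})(u-\sigma^*)\geq u-5n^{1-\eps}$ disjoint boundaries inside
$U$. They omit at most $5Kn^{1-\eps}\leq n^{1-\eps/2}$ elements.
\end{proof}

Proposition \ref{approx} and Theorem \ref{reduction} show that a set $U$ with $|V\setminus U|\leq\alpha n/2$ is
tileable exactly when it is null. In the language of matrices, this reads as follows.
\begin{thm}\label{tiling}
There is an absolute constant $n_0$ with the following property. Suppose $G$ has order $n\geq n_0$, and
$3\leq k\leq2\cdot10^{-5}\log n$. For $1\leq i<j\leq k$, let $U_{ij}\subseteq G$ be sets of a common size $u$ with
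\[
  \sum_{i<j}|G\setminus U_{ij}|\leq\frac n{100k^4}.
\]
Then the following are equivalent.
\begin{enumerate}
\item[(a)] There is a $k\times u$ matrix $(g_{it})$ over $G$ such that $t\mapsto g_{it}^{-1}g_{jt}$ is a bijection
onto $U_{ij}$ for all $i<j$.
\item[(b)] There are elements $b_1,\ldots,b_k\in G$ such that the product of the elements of $U_{ij}$ lies in
$b_i^{-1}b_jG'$ for all $i<j$.
\end{enumerate}
\end{thm}

By a \emph{partial difference matrix} we mean a matrix whose columns have disjoint boundaries.
\begin{cor}\label{complete}
Let $n$ and $k$ be as in Theorem \ref{tiling}. Every group of order $n$ has a $k\times(n-1)$ partial difference
matrix. If the group is good, then every partial difference matrix with $k$ rows and at most $n/(50k^6)$ columns
extends to a difference matrix with $k$ rows.
\end{cor}
\begin{proof}
Let $x$ be the product of all elements of $G$, in any order. The first claim follows from Theorem \ref{tiling}
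with $U_{ij}=G\setminus\{x\}$ and $b_i=1$.

The image of $x$ in $A$ is $|G'|$ times the sum of the elements of $A$. This sum is zero unless $A$ has a unique
involution, in which case it equals that involution. So if $x\notin G'$, then $|G'|$ is odd and the Sylow
2-subgroup of $A$ is nontrivial and cyclic, which means that $G$ is not good. Thus $V$ is null when $G$ is good.
It remains null when the boundaries of the given columns are removed. These contain at most $n/(100k^4)$ elements,
so Theorem \ref{tiling} applies.
\end{proof}

We arrive at our main result.
\begin{thm}\label{final}
Every good group $G$ of sufficiently large order $n$ satisfies
\[
  \omega(G)\geq10^{-5}\log n.
\]
Moreover, there is an absolute constant $c>0$ such that every good group $G$ has at least $c\log|G|$ pairwise
orthogonal complete mappings.
\end{thm}
\begin{proof}
Take $k=\lfloor2\cdot10^{-5}\log n\rfloor$, and apply Corollary \ref{complete} to the matrix with no columns. This
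gives $\omega(G)\geq k-2\geq10^{-5}\log n$ for all $n$ greater than some absolute constant $n_1\geq2$. For good
groups of order at most $n_1$, Proposition \ref{HP} gives $\omega(G)\geq1$. So the last assertion holds with
$c=\min(10^{-5},1/\log n_1)$.
\end{proof}

\end{document}
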